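\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\newtheorem{observation}{Observation}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}

\title{Counting Unit Circular Arc Intersections in $o(n^{4/3})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast the intersections of $n$ circular arcs of equal radius in the plane can be counted. The best known bound is $O(n^{4/3}\log^{16/3}n)$ [Wang, STACS 2026], and $n^{4/3}$ has been regarded as the optimal order. We first give a simple deterministic $O(n^{4/3})$-time algorithm. We then show that even this is not optimal: the problem can be solved deterministically in $o(n^{4/3})$ time on a real RAM. The same holds for counting line segment intersections and for Hopcroft's problem, which improves the $O(n^{4/3})$ bounds of Chan and Zheng. The proof uses compactness and gives no explicit rate for the saving. For arcs in general position with $K$ intersections, we also obtain expected time $O(n\log n+\eta(K/n)\,n^{2/3}K^{1/3})$, where $\eta(z)\to0$ as $z\to\infty$.
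\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ circular arcs of radius $1$ in the plane. We want to compute $K=\sum|\gamma\cap\gamma'|$, where the sum is over the unordered pairs of arcs of $S$ that lie on different circles. Agarwal, Pellegrini, and Sharir~\cite{APS} did this in $O(n^{4/3+\epsilon})$ time. Wang~\cite{W26} recently lowered the bound to $O(n^{4/3}\log^{16/3}n)$ and asked whether the polylogarithmic factor can be reduced. The natural target is $O(n^{4/3})$, because Erickson~\cite{Eri} proved an $\Omega(n^{4/3})$ lower bound for Hopcroft's problem (detecting an incidence between $n$ points and $n$ lines) in the restricted model of partitioning algorithms.

We reach this target and then go below it. Our main result, Theorem~\ref{thm:main}, is a deterministic algorithm with running time $o(n^{4/3})$. It is a single real RAM program, it applies only arithmetic operations and comparisons to real numbers, and it accepts degenerate input. It also solves Hopcroft's problem in $o(n^{4/3})$ time, so Erickson's bound does not extend to the real RAM. The factor saved over $n^{4/3}$ tends to infinity, but we do not estimate how fast. The $O(n^{4/3})$ bound has a short proof that does not depend on this part of the paper. For small $K$, Theorem~\ref{thm:K} gives expected time $O(n\log n+\eta(K/n)\,n^{2/3}K^{1/3})$ for a bounded function $\eta$ that tends to zero.

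\paragraph{Related work.}
Chazelle~\cite{Cha} counted segment intersections in $O(n^{4/3}\log^{1/3}n)$ time, and Matou\v{s}ek~\cite{Mat} solved Hopcroft's problem in $n^{4/3}2^{O(\log^*n)}$ time. Chan and Zheng~\cite{CZ} improved both bounds to $O(n^{4/3})$, the conjectured optimum. Their work led to the same bound for batched unit-disk range counting and for counting the intersections of full unit circles~\cite{W23}. A deterministic $O(n^{4/3})$ bound for distance selection is more recent~\cite{Wds}. For general algebraic arcs, an $O(n^{3/2+\epsilon})$-time counting algorithm is known~\cite{CCZ}. We know of no earlier $o(n^{4/3})$ real RAM algorithm for any of these problems.

\paragraph{Our approach.}
We write the number of intersections of two arcs as a signed sum of point-in-disk predicates. This leaves a problem about points and pseudo-lines, which nested primal and dual cuttings split into small instances at a loss of only a constant factor. The size of these cuttings is controlled by counting vertices, as in~\cite{Cha}; the nesting plays the role of the randomized fractional cascading of~\cite{CZ}. Following~\cite{Mat,CZ}, it then suffices to find shallow decision trees. The counting argument of Fredman~\cite{Fre}, as developed in~\cite{CZ}, reduces this to finding short certificates.

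The certificates are the main new ingredient. After a local rescaling, approximate coordinates decide every point-curve pair that is not almost incident. We show that nearly every almost incident pair is decided as well, because its equation lies in the ideal generated by the equations of pairs that are even closer to incidence. The idea of inferring signs from comparisons of magnitudes comes from the work of Kane, Lovett, and Moran~\cite{KLM} on linear forms. That configurations with many incidences have few degrees of freedom is known in another form from~\cite{DGOS}, and the use of ultraproducts for uniform bounds on ideals goes back at least to~\cite{DS}.

\paragraph{Outline.}
Section~\ref{sec:pre} fixes the notation and states the known results that we use. Section~\ref{sec:alg} contains the algorithms. Section~\ref{sec:con} treats the bichromatic problem, segments, and Hopcroft's problem.

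\section{Preliminaries}\label{sec:pre}

\paragraph{Points and curves.}
Let $U=[-0.45,0.45]$, and let $\Phi(x,a)$ be either $\sqrt{1-(x-a)^2}$ or $xa$. On $(-\frac12,\frac12)^2$, the function $\Phi$ is symmetric, analytic, and semialgebraic, and its mixed derivative $\Phi_{xa}$ is positive. On $U^2$ we have $1\le\Phi_{xa}\le\kappa$, where $\kappa=13$.

An \emph{instance of size $n$} consists of a set $P$ of at most $n$ \emph{points} $p=(x_p,y_p)$ and a set $Q$ of at most $n$ \emph{curves} $q=(a_q,b_q)$, with $x_p$ and $a_q$ in the interior of $U$. The curve $q$ is the graph $y=\Phi(x,a_q)-b_q$, and we call $a_q$ its \emph{slope}. The \emph{point-curve problem} is to count the pairs for which
\[
f(p,q)=y_p+b_q-\Phi(x_p,a_q)
\]
is positive, that is, for which $p$ is above $q$. Since $f$ is symmetric, we can exchange the roles of $P$ and $Q$; this is \emph{duality}.

The difference of two curves with slopes $a'>a$ has derivative between $a'-a$ and $\kappa(a'-a)$, so two curves cross at most once. We extend each curve beyond $U$ along its tangent lines, which preserves these bounds.

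\begin{observation}\label{obs:three}
Suppose that $q$ and $q'$ cross at abscissa $x_0$, and that a third curve $\tilde q$ crosses $q$ at abscissa $x_1\ne x_0$.
\begin{enumerate}
\item If $a_q$ is between $a_{\tilde q}$ and $a_{q'}$, then $\tilde q$ crosses $q'$ between $x_0$ and $x_1$.
\item If $a_{\tilde q}$ is between $a_q$ and $(a_q+a_{q'})/2$, then $\tilde q$ crosses $q'$ on the side of $x_0$ opposite to $x_1$, within distance $\kappa|x_1-x_0|$ of $x_0$.
\end{enumerate}
\end{observation}
\begin{proof}
Let $a_q<a_{q'}$ and $x_0<x_1$; the other cases are symmetric. In~(1), $\tilde q$ is above $q'$ at $x_0$ and below it at $x_1$. In~(2), the difference $q'-\tilde q$ at $x_0$ is positive and at most $\kappa(a_{\tilde q}-a_q)(x_1-x_0)$, and its derivative is at least $a_{q'}-a_{\tilde q}\ge a_{\tilde q}-a_q$.
\end{proof}

\paragraph{Tests and generic instances.}
Our point-curve algorithms read their input only through \emph{tests}. A test applies one of a fixed finite list of semialgebraic predicates, defined over $\Q$, to $O(1)$ input objects and $O(1)$ rational constants. It takes $O(1)$ time.

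An instance is \emph{generic} if its coordinates are algebraically independent over $\Q$. By symbolic perturbation~\cite{EM}, we only need to consider generic instances. Indeed, lower all points by $\varepsilon_0$ and add $\varepsilon_i$ to the $i$th input coordinate, where $\varepsilon_0,\varepsilon_1,\dots$ are successive positive infinitesimals. This does not change the answer. By quantifier elimination, a test on the perturbed input still takes $O(1)$ time. Any finite sequence of outcomes on that input defines a semialgebraic set with nonempty interior, and hence also occurs for a real generic instance. Raising the points instead of lowering them counts the pairs with $f\ge0$.

\paragraph{Cuttings.}
A \emph{cell} is a region of $U\times\R$ bounded by two vertical lines and two curves; its top or bottom, with the corresponding corners, may be at infinity. A \emph{cutting} is a subdivision of $U\times\R$ into cells. A curve \emph{crosses} a cell if it meets the interior, and it then does so in one connected \emph{chord}.

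\begin{theorem}[\cite{Cha,W23}]\label{thm:cut}
Let $\sigma$ be a cell crossed by $u$ curves, $v$ pairs of which cross in its interior, and let $z\ge1$. Then $\sigma$ can be subdivided into $O(1+(u/z)^{1.1}+v/z^2)$ cells, each crossed by at most $z$ of the curves. If $u/z$ is bounded by a constant, this takes $O(1+u)$ deterministic time.
\end{theorem}

This is the intersection-sensitive cutting theorem (see also~\cite[Theorem~1]{W26}) applied to the chords, with the resulting cells clipped to $\sigma$. Each of our cells is described by $O(1)$ input objects. In a generic instance, no input point lies on the boundary of a cell.

\paragraph{Other tools.}
We use three more known facts.
\begin{enumerate}
\item[(F1)] A set of $v$ distinct points and $v$ distinct simple curves, any two of which meet at most once, has $O(v^{4/3})$ incidences~\cite{Sze}.
\item[(F2)] A family of $u^{O(1)}$ polynomials of bounded degree in $O(u)$ real variables has $2^{O(u\log u)}$ sign vectors~\cite{PR}.
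\item[(F3)] A \emph{Nash function} is a smooth semialgebraic function. Over every real closed field, the inverse function theorem holds for Nash maps, the Nash germs at a point form a Noetherian ring, and a Nash germ that vanishes on a coordinate subspace lies in the ideal of the coordinates defining that subspace~\cite[Sections~2.9, 8.1, 8.2]{BCR}.
\end{enumerate}

\section{The algorithm}\label{sec:alg}

Section~\ref{sec:reduce} reduces arc intersection counting to the point-curve problem. We solve that problem in $O(n^{4/3})$ time in Section~\ref{sec:nested} and in $o(n^{4/3})$ time in Sections~\ref{sec:trees} and~\ref{sec:cert}.

\subsection{From arcs to points and curves}\label{sec:reduce}

Split each arc into at most three disjoint \emph{pieces}. A piece with center $c$ is the graph of $c_y\pm\sqrt{1-(x-c_x)^2}$ over an interval. Its \emph{type} records the sign and which ends of the interval are included. A comparison between pieces $\gamma$ and $\gamma'$ is \emph{separable} if it compares a number that depends only on $\gamma$ with a number that depends only on $\gamma'$. We write $[\,\cdot\,]$ for the indicator of a condition.

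\begin{observation}\label{obs:sum}
Once the types of $\gamma,\gamma'$ and the outcomes of $O(1)$ separable comparisons are fixed, the contribution of the pair to $K$ is a constant plus a signed sum of at most four terms of the form $[\,|u-u'|<\varrho\,]$ or $[\,|u-u'|\le\varrho\,]$. Here $\varrho\in\{1,2\}$, $u$ is the center or an endpoint of $\gamma$, and $u'$ is the center or an endpoint of $\gamma'$.
\end{observation}
\begin{proof}
Let $c,c'$ be the centers. Two separable comparisons detect the case $c=c'$, which contributes nothing. Otherwise, let $\Delta$ be the difference of the two functions on their common interval.

If the two signs agree, then $\Delta$ is a nonzero constant or is strictly monotone, according to the comparison of $c_x$ with $c'_x$. If they differ, then $\Delta$ is strictly concave or strictly convex, and its formula is symmetric about $\hat x=(c_x+c'_x)/2$. It is therefore strictly monotone on each side of $\hat x$. The order of $\hat x$ and the abscissas of the four endpoints is given by separable comparisons; for example, $\hat x<u_x$ means $c'_x<2u_x-c_x$. So we have to count the zeros of $\Delta$ on at most two disjoint intervals of known monotonicity.

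If $\Delta$ increases on $[\alpha,\beta]$, then it has $[\Delta(\beta)\ge0]-[\Delta(\alpha)>0]$ zeros there. At an excluded end we exchange the strict and weak inequalities, and the decreasing case is symmetric. At an endpoint $u$ of $\gamma$, and at $\hat x$, we have
\[
\Delta(u_x)=u_y-c'_y\pm\sqrt{1-(u_x-c'_x)^2},\qquad
\Delta(\hat x)=c_y-c'_y\pm\sqrt{4-(c_x-c'_x)^2}.
\]
The sign of the first value is determined by the signs of $u_y-c'_y$ and $|u-c'|-1$. The sign of the second is determined by those of $c_y-c'_y$ and $|c-c'|-2$. Endpoints of $\gamma'$ are handled in the same way.
\end{proof}

\begin{lemma}\label{lem:reduce}
If the point-curve problem can be solved in $O(n^{4/3})$ time, then the intersections between two sets of $n$ unit circular arcs can be counted in $O(n^{4/3})$ time. The same implication holds for $o(n^{4/3})$.
\end{lemma}
\begin{proof}
We first count the pairs $(u,u')$ from two point sets whose distance is less than (or at most)~$1$. By sorting, cover the points greedily by disjoint vertical strips of width $0.01$, and likewise by horizontal strips. Each nonempty square of this grid is within distance $1$ of $O(1)$ others, and all such pairs of squares are found in $O(n\log n)$ time. For a pair of squares, choose an input point in each, say $u_0$ and $u'_0$. The count is trivial unless $0.9\le|u_0-u'_0|\le1.1$. In that case, rotate by a multiple of $90^\circ$ so that $u_0-u'_0$ is within $45^\circ$ of the upward direction, and translate the midpoint of $u_0$ and $u'_0$ to the origin. All abscissas are now in $[-0.4,0.4]$, and $|u-u'|-1$ has the sign of $u_y-u'_y-\sqrt{1-(u_x-u'_x)^2}$. This is a point-curve instance. The sizes of these instances sum to $O(n)$, so the time bound carries over. Distance $2$ is handled by scaling.

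By Observation~\ref{obs:sum}, it remains to do such counting subject to prescribed outcomes of $d=O(1)$ separable comparisons. Let $T_d(n)$ be the time for $n$ objects in total. Split the objects according to whether their number in the first comparison is below, equal to, or above the median. The outcome of this comparison is then known for all pairs except those within the first part or within the third. Hence
\[
T_d(n)\le2T_d(n/2)+O(T_{d-1}(n)+n).
\]
Unrolling the recurrence bounds $T_d(n)/n^{4/3}$ by $O(\sum_j2^{-j/3}g(n/2^j))$, where $g(u)=(T_{d-1}(u)+u)/u^{4/3}$. This sum is bounded if $g$ is bounded, and it tends to zero if $g$ does.
\end{proof}

\subsection{Nested cuttings}\label{sec:nested}

Put $m=n^{1/3}$ and $N=n^{4/3}$. Let $\rho$ be a sufficiently large absolute constant. A \emph{scale} is a number $s=m/\rho^i\ge1$ with $i\in\{0,1,\dots\}$.

\begin{lemma}\label{lem:nested}
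For each scale $s=m/\rho^i$, there are a cutting $\Xi_i$ of the primal plane and, for each $\sigma\in\Xi_i$, a cutting $\Xi^*_\sigma$ of the dual plane, with the following properties.
\begin{enumerate}
\item $\Xi_i$ has $O(\rho^{2i})$ cells. Each is crossed by at most $n/\rho^i$ curves and contains at most $n/\rho^{2i}=s^2m$ points.
\item The cuttings $\Xi^*_\sigma$, $\sigma\in\Xi_i$, have $O(\rho^{4i})$ cells in total. Each cell of $\Xi^*_\sigma$ is crossed by the duals of at most $n/\rho^{3i}=s^3$ points of $P\cap\sigma$.
\item $\Xi_{i+1}$ refines $\Xi_i$, and $\Xi^*_{\sigma'}$ refines $\Xi^*_\sigma$ for each child $\sigma'$ of $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
At level $0$, each cutting has one cell. In the two recurrences below, the implied constants do not depend on $\rho$.

To obtain $\Xi_{i+1}$, apply Theorem~\ref{thm:cut} with $z=n/\rho^{i+1}$ in each cell of $\Xi_i$. Then add vertical cuts midway between points so that every cell contains at most $n/\rho^{2i+2}$ points. Each cell has $O(\rho^2)$ children. Since there are at most $n^2$ crossings in all,
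\[
|\Xi_{i+1}|\le O(\rho^{1.1})\,|\Xi_i|+O(\rho^{2i+2}).
\]
This gives~(1) when $\rho$ is large.

To obtain $\Xi^*_{\sigma'}$, apply Theorem~\ref{thm:cut} with $z=n/\rho^{3i+3}$ to the duals of $P\cap\sigma'$ in each cell $\tau\in\Xi^*_\sigma$. For a fixed $\tau$, the values $u/z$ sum to at most $\rho^3$ over the children $\sigma'$. For a fixed $\sigma'$, the values $v$ sum to at most $|P\cap\sigma'|^2$ over the cells $\tau$. Moreover, $\sum_{\sigma'\in\Xi_{i+1}}|P\cap\sigma'|^2\le n^2/\rho^{2i+2}$. Thus the total number $M_i$ of dual cells satisfies
\[
M_{i+1}\le O(\rho^2+\rho^{3.3})\,M_i+O(\rho^{4i+4}),
\]
which gives~(2) when $\rho$ is large. Property~(3) holds by construction.
\end{proof}

For $\sigma\in\Xi_i$ and $\tau\in\Xi^*_\sigma$, let $P_{\sigma\tau}$ be the set of points in $\sigma$ whose duals cross $\tau$. Let $Q_{\sigma\tau}$ be the set of curves that cross $\sigma$ and whose duals lie in $\tau$. We call $P_{\sigma\tau}\times Q_{\sigma\tau}$ a \emph{box} of scale $s$. The boxes of scale $s$ are disjoint sets of pairs, and each lies in a box of the preceding scale. There are $O(N/s^4)$ of them, and
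\[
|P_{\sigma\tau}|\le s^3,\qquad \sum_{\sigma,\tau}\bigl(|P_{\sigma\tau}|+|Q_{\sigma\tau}|\bigr)=O(n\rho^i)=O(N/s).
\]

A box has $O(1)$ children, so the next level is computed in time linear in the sizes of these lists. Suppose a pair of a box lies in none of its children. Then either its curve misses the child cell containing its point, or the same happens in the dual. Its sign is therefore known, and the positive pairs of this kind are counted by multiplying list sizes. Hence, in $O(N/s)$ time, we can build all levels down to scale $s$ and count the positive pairs outside the boxes of that scale.

Given an integer $1\le t\le n$, stop at the smallest scale with $s^3\ge t$, and split both sides of each box into batches of at most $t$ objects. This proves the following lemma.

\begin{lemma}\label{lem:self}
For $1\le t\le n$, an instance of size $n$ reduces in $O(t\,(n/t)^{4/3})$ time to $O((n/t)^{4/3})$ subinstances of size $t$.
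\end{lemma}

Taking $t=1$ and applying Lemma~\ref{lem:reduce}, we can already count arc intersections in $O(n^{4/3})$ time.

\subsection{From certificates to a faster algorithm}\label{sec:trees}

Fix $|P|$ and $|Q|$. A \emph{certificate} is a list of tests with prescribed outcomes such that all generic instances with these outcomes agree on the sign of $f(p,q)$ for every pair.

\begin{lemma}\label{lem:cert}
Let $\epsilon>0$, let $n$ be sufficiently large in terms of $\epsilon$, and fix $|P|,|Q|\le n$. There is a finite family of certificates, each with at most $\epsilon n^{4/3}$ tests, such that every generic instance satisfies one of them.
\end{lemma}

We postpone the proof to Section~\ref{sec:cert} and first derive the algorithm.

\begin{lemma}\label{lem:fast}
The point-curve problem can be solved deterministically in $o(n^{4/3})$ time.
\end{lemma}
\begin{proof}
Fix $\epsilon$, and choose $t\ge\epsilon^{-3}$ so that Lemma~\ref{lem:cert} holds for size $t$. Let $J\ge2$ bound the number of certificates in each of its families. We describe a decision tree for instances of a much larger size $u$. It starts with the reduction of Lemma~\ref{lem:self}, which makes $O(\epsilon u^{4/3})$ tests.

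Consider all tests that arise when a test from one of the certificates is applied to arbitrary objects of the instance. By (F2), they have $2^{O_\epsilon(u\log u)}$ outcome vectors on generic instances. We maintain the set of vectors that agree with the answers received so far. For each subinstance in turn, we check the certificate satisfied by the most of these vectors, which is at least a fraction $1/J$ of them. If it holds, the subinstance is solved. If it fails, we test all the at most $t^2$ pairs. A failure multiplies the number of vectors by at most $1-1/J$, so there are $O_\epsilon(u\log u)$ failures. The depth of the tree is therefore
\[
d=O(\epsilon u^{4/3})+O_\epsilon(u\log u).
\]
Thus there are decision trees for which the ratio $(d+u)/u^{4/3}$ is arbitrarily small.

To obtain a single algorithm, fix a Turing machine that enumerates all $u$ together with all collections of finite decision trees, one tree for each choice of $|P|,|Q|\le u$, and outputs the correct collections. Correctness on generic instances says that a semialgebraic set of wrong answers has empty interior, so it is decidable by Tarski's theorem. On an input of size $n$, run this machine for $n$ steps. Among the collections with $u\le n$ that it has output, and the trivial one for $u=1$, take the one with the smallest ratio. Its rational constants can be loaded in $O(n)$ time. Apply Lemma~\ref{lem:self} with $t=u$, and solve each subinstance by walking down its tree. The total time is $O(n+n^{4/3}(d+u)/u^{4/3})$, and the ratio tends to zero as $n\to\infty$.
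\end{proof}

\subsection{Proof of Lemma~\ref{lem:cert}}\label{sec:cert}

Let $\epsilon<1$ and let $h$ be the scale in $[1/\epsilon,\rho/\epsilon)$. It suffices to obtain certificates with $O(N/h)$ tests. In this section, $O(\cdot)$ and $\Omega(\cdot)$ hide only absolute constants, and all scales are at least $h$. Every other parameter that we choose is bounded in terms of $\epsilon$, and $n$ is fixed and large compared with all of them.

There are countably many certificates of the required length. If no finite family of them suffices, then there is a sequence of generic instances whose $j$th member violates the first $j$ certificates. By a diagonal argument, we pass to a subsequence along which every semialgebraic function of the input defined over $\Q$ converges in $[-\infty,\infty]$. In particular, every test has an eventually constant outcome. We may thus treat the sequence as a single instance with a fixed combinatorial structure and moving coordinates. For nonnegative quantities, we write $u\lesssim v$ if $u/v$ stays bounded along the sequence, and $u\ll v$ if $u/v\to0$. For the positive quantities that we use, either $u\lesssim v$ or $v\ll u$.

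We will construct one certificate with $O(N/h)$ tests that all sufficiently late members of the sequence satisfy. This contradicts the choice of the sequence.

\subsubsection{Reducing to a sparse graph}

We view a set of pairs as a bipartite graph on $P\cup Q$. The edges at a curve are sorted by the abscissas of their points, and the edges at a point by the slopes of their curves. A graph $G$ is \emph{separated} if each edge $e=(p,q)$ has an open interval $I_e\ni x_p$ such that
\begin{itemize}
\item the intervals of the edges at any one curve are disjoint, and
\item every other curve adjacent to $p$ in $G$ crosses $q$ over $I_e$,
\end{itemize}
and if the same holds in the dual. Subgraphs of a separated graph are separated. Two curves in a separated graph have at most one common neighbor, because they cross at most once.

\begin{lemma}\label{lem:graph}
There are a graph $E$ with $O(h^2N)$ edges and $O(N/h)$ tests whose outcomes, together with the signs of $f$ on $E$, determine all signs of $f$. In addition:
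\begin{enumerate}
\item For each scale $s$, $Q$ is partitioned into \emph{groups} of at most $s^2m$ curves, and only $O(N/s)$ pairs (point, group) are joined by an edge. The dual statement also holds.
\item For each scale $s$, the edges are partitioned into \emph{patches}. A patch has at most $s^3$ points, all from one group, and at most $s^3$ curves, all from one group. Its edges at any vertex are consecutive in $E$. The numbers of vertices of the patches sum to $O(N/s)$.
\item The groups and patches of a smaller scale refine those of a larger scale.
\item Every $E'\subseteq E$ has a separated subgraph with $\Omega(|E'|/h^3)$ edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Build the structure of Section~\ref{sec:nested} down to scale $h$, and build it again with the roles of $P$ and $Q$ exchanged. Record the $O(N/h)$ tests made. Only the pairs that lie in a box of scale $h$ in both structures are left undecided, and there are $O(h^3\cdot N/h)$ of them. Each of these pairs has four cells of scale $h$, two in each plane, in which it appears as a point and a chord. We call the cells of the cuttings $\Xi_i$ of the two structures \emph{main cells}.

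For each cell of scale $h$, record the left-to-right order of its points and chord endpoints. Also record the cyclic order of its corners and chord endpoints along the boundary, including ties. A given order is verified by testing consecutive elements, so this takes $O(N/h)$ tests. We now discard pairs in two ways.

First, discard a pair if in one of its four cells the point lies outside the horizontal range of the chord. The sign of such a pair is determined by whether the nearer end of the chord is on the top or the bottom of the cell.

Second, consider a pair $(p,q)$ in its primal main cell. The difference of two curves is monotone, so some corner of the cell is strictly above $q$ and some corner is strictly below $q$. Color the pair by two such corners and the sign of $f(p,q)$. Take two pairs $(p,q)$ and $(p,q')$ of the same color. The parts of the boundary above $q$ and above $q'$ are arcs that contain a common corner and avoid a common corner. Hence either their endpoints strictly interleave, and then $q$ and $q'$ cross inside the cell, or the arcs are nested. If they are nested, then so are the regions above the two chords, and the sign of one pair implies that of the other. For each point and color, we keep only the pairs with a minimal arc if $f>0$, and only those with a maximal arc if $f<0$. We then color and prune the remaining pairs in the same way in their dual main cells. What is left is $E$.

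A group is the set of points, or of dual points, in one main cell. Then~(1) follows from Lemma~\ref{lem:nested}(1). A patch is the set of edges that share a box of scale $s$ in both structures. At a fixed vertex, the boxes of one structure correspond to the chords of that vertex in the cells of one cutting. These chords have disjoint horizontal ranges. By the first pruning step and Lemma~\ref{lem:nested}(3), each neighbor lies in the range of the corresponding chord. So each structure divides the sorted edge lists into $O(N/s)$ intervals in total, and so does their common refinement. This proves~(2) and~(3).

For~(4), restrict $E'$ to its most frequent pair of colors. A curve has at most $h^3$ edges into one primal main cell of scale $h$, and the dual statement holds as well. We can therefore greedily keep a fraction $\Omega(h^{-3})$ of the edges so that each of these numbers is at most one. The horizontal ranges of the chords in the main cells serve as the intervals $I_e$.
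\end{proof}

\subsubsection{Finding a common unit of length}

Distances between consecutive neighbors of a curve may have unbounded ratios along the sequence. We show that a dense separated graph has large parts in which one unit of length is nevertheless adequate.

For a graph $G_1$ and a closed interval $I$, let $\nu_q(I)$ be the number of neighbors of $q$ in $G_1$ with abscissa in $I$. Let $x_1<x_2<\cdots$ be the abscissas of all neighbors of $q$. If $e$ is the $i$th edge at $q$, its \emph{$k$-window} is $[x_{i-k},x_{i+k}]$, provided that these indices exist. Let $W_e(k)$ be the length of this window. A \emph{jump} is a pair $(e,k)$ such that $k$ is a power of two and $W_e(k)\ll W_e(2k)$.

\begin{lemma}\label{lem:jumps}
For each $c\in(0,1)$ there are constants $c_1>0$ and $\Lambda$ with the following property. Every separated $G\subseteq E$ with $|G|\ge cN$ has subgraphs $Z\subseteq G_1\subseteq G$, with $|Z|\ge c_1N$, such that, with respect to $G_1$:
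\begin{enumerate}
\item For each scale $s\ge\Lambda$, all but $2N/s$ edges $(p,q')\in G_1$ satisfy
\begin{equation}\label{eq:transfer}
\nu_q(I)\le s^3\nu_{q'}(I)+3
\end{equation}
for every $I\ni x_p$ and every $(p,q)\in G_1$ with $q$ and $q'$ in the same group of scale $s$.
\item There are $O(\Lambda N)$ jumps $(e,k)$ with $e\in Z$ and $k\ge3\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $|G|=\lceil cN\rceil$. Let $s_0$ be the smallest scale above a sufficiently large constant depending on $c$, and let $\Lambda\ge5s_0^6$ be an integer constant.

\emph{The graph $G_1$.} Rank the curves in each group of scale $s_0$ by slope. The \emph{predecessor} and \emph{successor} of an edge $(p,q)$ are the neighbors of $p$ in $G$ that come immediately before and after $q$ in its group. Both exist for all but $O(N/s_0)$ edges. Call the difference of their ranks the \emph{spread} of the edge. Different edges at $q$ have different successors, so at most $cN/4$ edges have spread at most $cm/4$. Hence at least $cN/2$ edges have spread between $cm/4$ and $s_0^2m$. For some $g$, the set $G_1$ of edges with spread in $[g,2g]$ then has size $\Omega(cN/\log(s_0/c))$.

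\emph{Proof of (1).} Let $s\ge s_0$. Let $\chi_q(I)$ be the number of curves in the scale-$s$ group of $q$ that cross $q$ over $I$. Call $(p,q)\in G_1$ \emph{$s$-good} if $\chi_q(I)\le s^3\nu_q(I)$ for all $I\ni x_p$. We bound the number of other edges as in the Hardy--Littlewood maximal inequality. Those at $q$ are covered by intervals with $\nu_q(I)<\chi_q(I)/s^3$, and a minimal subcover contains no abscissa three times. So there are at most $2s^2m/s^3$ of them at $q$, and at most $2N/s$ in total.

We claim that an $s$-good edge $e'=(p,q')$ satisfies~\eqref{eq:transfer}. Let $e=(p,q)\ne e'$. The two curves cross at an abscissa $x_0\in I_e\cap I_{e'}$. Let $I'$ be the convex hull of $I\cup\{x_0\}$. Since $I'\setminus I\subseteq I_{e'}$, we have $\nu_{q'}(I')=\nu_{q'}(I)$. Consider an edge $\tilde e$ counted by $\nu_q(I)$, other than $e$, the first, and the last. Then $I_{\tilde e}\subseteq I$. Take its predecessor if $a_q<a_{q'}$, and its successor otherwise. This curve belongs to the scale-$s$ group of $q'$ and crosses $q$ over $I_{\tilde e}$. By Observation~\ref{obs:three}(1), it crosses $q'$ over $I'$. Different edges $\tilde e$ give different curves, so $\nu_q(I)-3\le\chi_{q'}(I')\le s^3\nu_{q'}(I)$.

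\emph{The graph $Z$.} Call the $i$th edge of $G_1$ at a curve \emph{balanced} if
\begin{equation}\label{eq:balanced}
x_{i+k}-x_i\lesssim x_{i+1}-x_{i-\Lambda k}
\quad\text{and}\quad
x_i-x_{i-k}\lesssim x_{i+\Lambda k}-x_{i-1},
\end{equation}
each for all $k\ge1$ for which its indices exist. Let $Z$ be the set of balanced edges. We show that $|Z|\ge|G_1|/4$.

For each point and each group of scale $s_0$, list the edges of $G_1$ between them by slope. Cut the list into runs of $16$ and a shorter remainder. In each run, match the $j$th edge with the $(j+8)$th. Only $O(N/s_0)$ edges are unmatched or not $s_0$-good. As $s_0$ is large, at least $|G_1|/4$ matched pairs consist of two $s_0$-good edges. It suffices to find a balanced edge in each such pair $e=(p,q)$, $e'=(p,q')$, where $a_q<a_{q'}$.

Two steps in the list increase the rank by at least the spread of the middle edge. So the ranks of $q$ and $q'$ differ by at least $4g$. It follows that every successor of a $G_1$-edge at $q$ has a smaller slope than every predecessor of a $G_1$-edge at $q'$. Hence either all these successors have slope at most $(a_q+a_{q'})/2$, or all these predecessors have slope at least $(a_q+a_{q'})/2$. We show that $e$ is balanced in the first case. The same argument with predecessors shows that $e'$ is balanced in the second.

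Let $e$ be the $i$th edge at $q$, let $x_0\in I_e$ again denote the crossing abscissa of $q$ and $q'$, and put $d=x_{i+1}-x_{i-\Lambda k}$. The successors of the $\Lambda k-1$ edges just before $e$ cross $q$ over $[x_0-d,x_0)$. By Observation~\ref{obs:three}(2), they cross $q'$ over $I=[\min(x_0,x_i),\,x_{i+1}+\kappa d]$. Using first that $e'$ is good, and then~\eqref{eq:transfer} for the good edge $e$, we get
\[
\Lambda k-1\le s_0^3\,\nu_{q'}(I)\le s_0^3\bigl(s_0^3\,\nu_q(I)+3\bigr).
\]
Thus $\nu_q(I)\ge k+1$. As $x_{i-1}\notin I$, we obtain $x_{i+k}-x_i\le(1+\kappa)d$. This is the first inequality of~\eqref{eq:balanced}, and the second is its mirror image.

\emph{Proof of (2).} Let $(e,k)$ be a jump with $k\ge3\Lambda$, where $e\in Z$ is the $i$th edge at $q$. Some gap between consecutive abscissas in the $2k$-window is $\gg W_e(k)$. By symmetry, suppose that it lies to the right of $x_i$, and let $[x_j,x_{j+1}]$ be the first such gap on that side. Then $i+k\le j<i+2k$ and $x_j-x_i\ll x_{j+1}-x_j$.

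For $1\le l\le k/(3\Lambda)$, the edge with index $j-l$ is not balanced. Indeed, $j-l-\Lambda(l+1)\ge i$, so~\eqref{eq:balanced} with $l+1$ in place of $k$ would give $x_{j+1}-x_{j-l}\lesssim x_j-x_i$. Thus $e$ is within $2k$ positions of a maximal run of unbalanced edges of length $\ell\ge k/(6\Lambda)$. Charge the jump to this run. A run of length $\ell$ is charged at most $4k$ times for each power of two $k\le6\Lambda\ell$, and hence $O(\Lambda\ell)$ times in all. The runs are disjoint, which proves~(2).
\end{proof}

For a graph $H\subseteq E$ and a scale $R$, a \emph{block} is a connected component of the intersection of $H$ with a patch of scale $R$.

\begin{lemma}\label{lem:blocks}
For each $c\in(0,1)$ there is $c'>0$ with the following property. Let $\mathcal R:\mathbb N\to\mathbb N$ be any function, and let $n$ be large in terms of $c$ and $\mathcal R$. For every separated $G\subseteq E$ with $|G|\ge cN$, there are a subgraph $H\subseteq G$ with $|H|\ge c'N$, an integer $\mu$, and a scale $R\ge\mathcal R(\mu)$ such that each block has a unit $w>0$, equal to the difference of two abscissas of $P$, for which
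\begin{enumerate}
\item $|x_p-x_{p'}|\lesssim w$ for all points $p,p'$ of the block;
\item among any $\mu+1$ neighbors of a curve in the block, two satisfy $w\lesssim|x_p-x_{p'}|$.
\end{enumerate}
Each block also has a unit $w'>0$ with the dual properties for slopes.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:jumps} to $G$, obtaining $Z\subseteq G_1$. Then apply its dual to $Z$, obtaining $Z^*\subseteq G_1^*\subseteq Z$. Primal windows refer to $G_1$ and dual windows to $G_1^*$. There are constants $c'$, $C$, and $k_0$, independent of $\mathcal R$, such that $|Z^*|\ge4c'N$ and the edges of $Z^*$ have at most $CN$ primal and dual jumps with $k\ge k_0$. We take $k_0$ to be a power of two.

Define scales $R_j$ and powers of two $k_j$ successively. Let $R_j$ be the smallest scale that exceeds $\mathcal R(2k_j)$, $4/c'$, and both constants $\Lambda$. Let $k_{j+1}$ be the smallest power of two that exceeds $4R_j^3k_j$. Among the first $\lceil C/c'\rceil$ ranges $[k_j,k_{j+1})$, one contains at most $c'N$ of the jumps. For this $j$, put $k=k_j$, $k'=k_{j+1}$, $R=R_j$, and $\mu=2k$.

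Obtain $H$ from $Z^*$ by deleting every edge that, in the primal or the dual, has a jump in this range, is exceptional in Lemma~\ref{lem:jumps}(1) for $s=R$, or has no $k'$-window. We delete at most $c'N+4N/R+4k'n\le3c'N$ edges. Each $e\in H$ satisfies $W_e(k')\lesssim W_e(k)$.

Let $e$ and $e'$ be edges of one block with a common vertex. We claim that the $k'$-window of $e$ contains the $k$-window of $e'$. If they share a curve, then their indices differ by at most $R^3$ by Lemma~\ref{lem:graph}(2), and the claim follows. If they share a point, then their curves are in the same group of scale $R$. We apply~\eqref{eq:transfer} to each half of the $k'$-window of $e$. Each half contains at least $(k'-2)/R^3\ge k+1$ neighbors of the curve of $e'$, and again the claim follows.

Hence $W_{e'}(k)\lesssim W_e(k)$, and vice versa. The block is connected and does not change along the sequence, so all its values $W_e(k)$ are comparable to any one of them, which we take as $w$. Following paths in the block gives~(1). Among $2k+1$ edges at a curve, the $k$-window of the middle one lies between the two outer ones, which gives~(2). The dual argument is identical.
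\end{proof}

\subsubsection{Certifying the edges of a block}

Consider a block. Let $\bar x$ be the abscissa of one of its points, let $\bar a$ be the slope of one of its curves, and put $\omega=(\bar x,\bar a,w,w')$. We introduce the local coordinates
\[
X_p=\frac{x_p-\bar x}{w},\quad
Y_p=\frac{y_p-\Phi(x_p,\bar a)}{ww'},\quad
A_q=\frac{a_q-\bar a}{w'},\quad
B_q=\frac{b_q-\Phi(\bar x,a_q)+\Phi(\bar x,\bar a)}{ww'}.
\]
For an edge $e=(p,q)$ we then have $f(p,q)=ww'F_e$, where
\[
F_e=Y_p+B_q-\Psi(X_p,A_q,\omega),\qquad
\Psi(X,A,\omega)=\int_0^X\!\!\int_0^A\Phi_{xa}(\bar x+w\xi,\bar a+w'\alpha)\,d\alpha\,d\xi .
\]
The domain of $\Psi$ is the open set on which $\bar x$, $\bar x+wX$, $\bar a$, and $\bar a+w'A$ lie in $(-\frac12,\frac12)$; note that it allows $w=0$ and $w'=0$. The function $\Psi$ is analytic, and it is semialgebraic on the dense set $ww'\ne0$. So it is a Nash function. Also, $\Psi_{XA}>0$.

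By Lemma~\ref{lem:blocks}(1), all $X_p$ and $A_q$ have finite limits, as does $\omega$. Sort the numbers $Y_p$ and $-B_q$ in one list. Break the list into \emph{layers} at the gaps that tend to infinity, and call the first number of a layer its \emph{offset}. Subtract the offset from all numbers of its layer. This does not change $F_e$ for an edge within a layer. Let $z$ be the vector consisting of $\omega$ and all the shifted local coordinates. It converges to a finite vector $z_0$, and the limiting arguments of $\Psi$ lie in its domain.

An edge is \emph{tight} if it lies within a layer and $F_e(z_0)=0$. Order the tight edges of the block by increasing $|f|$; from now on, \emph{earlier} and \emph{later} refer to this order. Regard the coordinates of $z$ as independent variables, and let $\mathcal O$ be the ring of germs of continuous functions at $z_0$. A tight edge $e$ is \emph{dependent} if $F_e$ lies in the ideal of $\mathcal O$ generated by the functions of the earlier tight edges. Otherwise it is \emph{independent}. Let $D$ be the set of independent edges of all blocks.

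\begin{lemma}\label{lem:settle}
The signs of $f$ on $H$ are implied by the outcomes of $O(N/R+|D|)$ tests.
\end{lemma}
\begin{proof}
In each block, test that $w,w'>0$, that each coordinate of $z$ lies in a sufficiently small rational interval around its limit, and that consecutive offsets increase by more than a sufficiently large integer. The blocks have $O(N/R)$ vertices in total, so these are $O(N/R)$ tests. They determine the signs of the edges between different layers, because $\Psi$ is bounded near $z_0$. By continuity, they also determine the signs of the other edges that are not tight.

Let $e_1,e_2,\dots$ be the independent edges of the block, in order. Test the sign of each. The ratios $\lambda_j=F_{e_j}/F_{e_{j+1}}$ have limits in $[-1,1]$; test that each lies in a sufficiently small rational interval around its limit.

Let $e$ be a dependent edge, and let $e_1,\dots,e_i$ be the independent edges earlier than $e$. By induction on the order, $F_e=\sum_{j\le i}g_jF_{e_j}$ near $z_0$, with $g_j\in\mathcal O$. Here $i\ge1$, since $F_e$ is not the zero germ. Therefore
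\[
\frac{F_e}{F_{e_i}}=\sum_{j\le i}g_j(z)\,\lambda_j\lambda_{j+1}\cdots\lambda_{i-1}.
\]
The right side is a continuous function of $z$ and the ratios. Since $|F_e|\ge|F_{e_i}|$ along the sequence, its absolute value at the limit is at least $1$. So it has constant sign when the tested intervals are small enough, and the tests determine the sign of $F_e$. All late members of the sequence pass these tests.
\end{proof}

\subsubsection{Bounding the number of independent edges}

A \emph{configuration} consists of a bipartite graph and a real vector $z_0$, which gives a value to $\omega$ and local coordinates to the vertices, such that $F_e$ is defined and vanishes at $z_0$ for every edge $e$. The tight edges of a block form a configuration. A \emph{construction} starts with a set $V_0$ of vertices, the \emph{seed}, and adds vertices one at a time. Each new vertex must have two \emph{defining edges} to vertices already present, and these two vertices must have different first coordinates ($X$ or $A$) in $z_0$.

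\begin{lemma}\label{lem:noether}
For every sequence of integers $v_0,v_1,\dots$ there is an integer $L$ with the following property. Let $V_0\subseteq V_1\subseteq\dots\subseteq V_L$ be stages of a construction in a configuration, with $|V_j|\le v_j$. For $1\le j\le L$, let $t_j$ be an edge with both ends in $V_j$. Then, for some $j$, the germ $F_{t_j}$ lies in the ideal of $\mathcal O$ generated by $F_{t_1},\dots,F_{t_{j-1}}$ and the functions of the defining edges of $V_j$.
\end{lemma}
\begin{proof}
Suppose there is a counterexample for every $L$, and take a nonprincipal ultrafilter on the values of $L$. For each $j$, the first $j$ stages and the edges $t_1,\dots,t_j$ have finitely many combinatorial types, so one type occurs for almost all $L$. We obtain an infinite construction with a finite seed, and edges $t_1,t_2,\dots$, with coordinates in the ultrapower $\mathbb K$ of $\R$. This field is real closed, and $\Psi$ extends to a Nash function over it.

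Let $\theta$ consist of $\omega$ and the coordinates of the seed. Let $\phi$ be the vector of the functions of the defining edges of $V_j$. As a map of $\omega$ and the coordinates of $V_j$, the pair $(\theta,\phi)$ has a block triangular Jacobian. The diagonal block of a point $p$ constructed from $q$ and $q'$ has determinant
\[
\Psi_X(X_p,A_{q'},\omega)-\Psi_X(X_p,A_q,\omega).
\]
This is nonzero because $A_q\ne A_{q'}$ and $\Psi_{XA}>0$. The same holds for a constructed curve. By (F3), $(\theta,\phi)$ is a local system of Nash coordinates. Setting $\phi=0$ in $F_{t_j}$ gives a Nash germ $g_j(\theta)$ such that $F_{t_j}-g_j$ lies in the ideal generated by the entries of $\phi$.

All the germs $g_j$ belong to the Noetherian ring of Nash germs in the finitely many variables $\theta$. So some $g_j$ lies in the ideal generated by $g_1,\dots,g_{j-1}$. For this $j$, the required relation for $F_{t_j}$ holds on a ball over $\mathbb K$, with continuous semialgebraic coefficients. Fix formulas that define these coefficients using parameters from $\mathbb K$. It is a first-order property of the coordinates that, for some parameters and some radius, these formulas define continuous functions that satisfy the relation on the ball of that radius. By \L o\'s's theorem, almost all of the counterexamples have this property, a contradiction.
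\end{proof}

\begin{observation}\label{obs:ST}
If a set of $M$ tight edges of a block has $v$ vertices, then $M=O(\mu v^{4/3})$.
\end{observation}
\begin{proof}
Pass to a subgraph of minimum degree at least $M/v$. At $z_0$, its edges are incidences between the points $(X_p,Y_p)$ and the curves $Y=\Psi(X,A_q,\omega)-B_q$. Two distinct curves of this kind meet at most once. Identify the objects that coincide at $z_0$, leaving $v'\le v$ objects. By Lemma~\ref{lem:blocks}(2) and its dual, each is incident to at least $M/(\mu v)$ others. By (F1), $M/(\mu v)=O(v'^{1/3})$.
\end{proof}

\begin{lemma}\label{lem:few}
For all $\delta>0$ and $\mu$, there is a number $R_0(\delta,\mu)$ such that $R\ge R_0(\delta,\mu)$ implies $|D|\le\delta N$.
\end{lemma}
\begin{proof}
Let $\bar r$ be a sufficiently large constant depending on $\delta$ and $\mu$. Let $r_0$ be the scale in $[\bar r,\rho\bar r)$, and let $r_j=\rho^jr_0$. Take $L$ from Lemma~\ref{lem:noether} for $v_j=\lceil2(\rho^{j+1}\bar r)^3\rceil$, and put $R_0=\rho^{L+1}\bar r$. Suppose that $R\ge R_0$ and $|D|>\delta N$.

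Put $D_L=D$. For $j=L,\dots,1$, obtain $D_{j-1}$ from $D_j$ as follows: at each vertex of each patch of scale $r_j$, delete the $\lceil r_j^{0.9}\rceil$ latest edges of $D_j$ in that patch, or all of them if there are fewer. By Lemma~\ref{lem:graph}(2), we delete $O(N\sum_jr_j^{-0.1})\le\delta N/2$ edges in total.

The patches of scale $r_0$ have $O(N/r_0)$ vertices in total. So in some such patch $\Pi_0$, the graph $D_0$ has a connected component $E_0$ with average degree $\Omega(\delta r_0)$. This component lies in one block, where the rest of the proof takes place. By Observation~\ref{obs:ST}, it has $\Omega((\delta r_0/\mu)^3)$ vertices, and hence at least $r_0^{3.5}$ edges. We use its vertex set as the seed $V_0$. Let $\Pi_j$ be the patch of scale $r_j$ that contains $\Pi_0$.

Call an edge $e$ \emph{$j$-spanned} if both of its ends can be constructed from $V_0$ using only tight edges of $\Pi_j$ that are earlier than $e$. The edges of $E_0$ are $0$-spanned. We claim that, for $1\le j\le L$, there is a set $E_j\subseteq D_j\cap\Pi_j$ of at least $r_j^{3.5}$ edges, each of which is $j$-spanned and later than some edge of $E_{j-1}$.

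Assume that $E_{j-1}$ is given. By Observation~\ref{obs:ST}, it has $\Omega(\mu^{-3/4}r_j^{2.625})$ vertices. For each such vertex $v$, choose an edge $e_v\in E_{j-1}$ at $v$. Since $e_v$ was not deleted from $D_j$, there are at least $r_j^{0.9}$ later edges of $D_j\cap\Pi_j$ at $v$. Direct them away from $v$. We obtain $\Omega(\mu^{-3/4}r_j^{3.525})$ directed edges, and the tail of each can be constructed using only earlier edges.

Now consider the edges directed into one vertex. Among the $\mu+1$ earliest of them, two have tails with different first coordinates in $z_0$, by Lemma~\ref{lem:blocks}(2) or its dual. These two edges can serve as defining edges for the vertex. So every incoming edge after the first $\mu+1$ is $j$-spanned. The patch $\Pi_j$ has at most $2r_j^3$ vertices, and an edge has at most two directions. The number of $j$-spanned edges that we have found is therefore at least
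\[
\Omega(\mu^{-3/4}r_j^{3.525})-(\mu+1)r_j^3\ge r_j^{3.5}.
\]
This proves the claim.

Going backward from any edge of $E_L$, choose edges $t_j\in E_j$ such that $t_1,\dots,t_L$ is increasing. Concatenate the constructions of their ends, skipping vertices that are already present. Let $V_j$ be the stage reached after the construction for $t_j$. It lies in $\Pi_j$, so $|V_j|\le v_j$, and all its defining edges are earlier than $t_j$. By Lemma~\ref{lem:noether}, some $t_j$ is dependent. This contradicts $t_j\in D$.
\end{proof}

\subsubsection{Assembling the certificate}

Start with the tests of Lemma~\ref{lem:graph}. As long as more than $N/h$ edges of $E$ have an undetermined sign, they contain a separated graph with at least $cN$ edges, for a constant $c=\Omega(h^{-4})$. Let $c'$ be given by Lemma~\ref{lem:blocks}, and put
\[
\delta=c'/h^3,\qquad \mathcal R(\mu)=\lceil\max\{1/\delta,\,R_0(\delta,\mu)\}\rceil .
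\]
This is not circular, because $c'$ does not depend on $\mathcal R$. By Lemmas~\ref{lem:blocks}, \ref{lem:settle}, and~\ref{lem:few}, we can determine the signs of at least $c'N$ further edges with $O(\delta N)$ tests. This happens $O(h^2/c')$ times, at a total cost of $O(N/h)$ tests. Finally, we test the at most $N/h$ remaining edges directly.

We have obtained a certificate with $O(N/h)$ tests that all late members of the sequence satisfy. The lower bound required of $n$ depends only on $\epsilon$, and not on the sequence. This proves Lemma~\ref{lem:cert}.

\subsection{Putting it all together}

Apply Lemmas~\ref{lem:reduce} and~\ref{lem:fast} to two copies of $S$. Pairs of arcs on a common circle contribute nothing, so the result is $2K$.

\begin{theorem}\label{thm:main}
There is a deterministic real RAM algorithm that counts the intersections of $n$ circular arcs of equal radius in the plane in $o(n^{4/3})$ time.
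\end{theorem}

\subsection{A further improvement}

Wang's $K$-sensitive algorithm~\cite{W26} calls a worst-case algorithm as a black box, so Theorem~\ref{thm:main} removes the factor $\log^{16/3}n$ from its running time. Random sampling, which de Berg and Schwarzkopf~\cite{BS} used for segments, gives a cleaner bound. Let $T(u)$ be the worst-case time of Theorem~\ref{thm:main} on at most $u$ arcs, and let $\eta(z)$ be the supremum of $T(u)/u^{4/3}$ over the positive integers $u\ge z$. The function $\eta$ is bounded and decreases to zero.

\begin{theorem}\label{thm:K}
For $n$ circular arcs of equal radius in general position, the number $K$ of intersections can be computed in $O(n\log n+\eta(K/n)\,n^{2/3}K^{1/3})$ expected time.
\end{theorem}
\begin{proof}
We may assume that the arcs are $x$-monotone. Put $z=K/n$. Draw $n$ independent random pairs of arcs, let $Y$ be their total number of intersections, and put $y=\min\{n,1+Y\}$. The mean of $Y$ is between $2z$ and $4z$, and its variance is $O(z)$. Hence $\Pr[y<z]=O(1/z)$ by Chebyshev's inequality, and $\mathbf E[y^{1/3}]=O(1+z^{1/3})$.

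Build the vertical decomposition of $\lceil n/y\rceil$ random arcs, with its conflict lists, by randomized incremental construction. Let $n_\sigma$ be the number of arcs that meet the cell $\sigma$. By the Clarkson--Shor analysis~\cite{CS}, this takes $O(n\log n+K/y)$ expected time, and
\[
\mathbf E\Bigl[\sum_\sigma\bigl(1+(n_\sigma/y)^2\bigr)\Bigr]=O(n/y+K/y^2).
\]
Apply Theorem~\ref{thm:main} to the arcs clipped to each cell $\sigma$, at a cost of $O(\eta(y)\,y^{4/3}(1+(n_\sigma/y)^2))$. For a given $y\ge z$, the total expected time is $O(n\log n+\eta(z)\,ny^{1/3})$. For a given $y<z$, it is $O(n\log n+K)$. Averaging over $y$ proves the theorem.
\end{proof}

\section{Concluding remarks}\label{sec:con}

We have shown that $n^{4/3}$ is not the real RAM complexity of counting unit circular arc intersections. This is consistent with~\cite{Eri}, since a partitioning algorithm cannot infer signs from ratios of values of $f$, as Lemma~\ref{lem:settle} does. The $o(n^{4/3})$ algorithm is of theoretical interest only, and Lemma~\ref{lem:noether} and the compactness argument leave its rate unspecified. It remains open to find an explicit rate, and in particular to decide whether $O(n^{4/3-\delta})$ time is possible for some $\delta>0$.

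\paragraph{The bichromatic problem.}
Lemma~\ref{lem:reduce} applies to two arbitrary sets of arcs. So the intersections between $n$ red and $n$ blue arcs of equal radius can also be counted deterministically in $o(n^{4/3})$ time.

\paragraph{Hopcroft's problem and the segment case.}
Given $n$ points and $n$ lines, apply a shear so that no line is vertical, and scale the axes so that all abscissas and slopes lie in the interior of $U$. Lemma~\ref{lem:fast} with $\Phi(x,a)=xa$ counts the pairs with $f\ge0$ and the pairs with $f>0$. Their difference is the number of incidences. For two segments on different lines, the function $\Delta$ in the proof of Observation~\ref{obs:sum} is linear. Its direction of monotonicity is given by a separable comparison of slopes, and its sign at an endpoint is a point-line predicate. The recursion in Lemma~\ref{lem:reduce} then applies without change. Hence both the incidences between $n$ points and $n$ lines and the intersections of $n$ line segments can be counted deterministically in $o(n^{4/3})$ time.

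\end{document}
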